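\documentclass[reqno,11pt]{amsart}

\usepackage{a4wide,amsmath,amssymb,mathtools,longtable}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\newcommand{\id}{{\rm id}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ins}{ins}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title[Conformal and Sobolev removability]{Equivalence of conformal and
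Sobolev removability in the plane and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Conformal removability, Sobolev space, divergence-free vector
field, extremal length}
\subjclass[2020]{30C35, 30C62, 46E35}

\begin{document}
\begin{abstract}
We prove that a compact subset of the plane is removable for conformal
homeomorphisms if and only if it is removable for continuous
\(W^{1,2}\) functions, which answers a question of Jones and Smirnov.
We also characterise these sets in terms of extremal length, and we show
that conformal removability is local and is preserved by unions.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
A compact set \(E\subseteq\C\) is called conformally removable if every
homeomorphism of the Riemann sphere which is conformal outside \(E\) is a
M\"obius transformation. This property yields uniqueness in conformal
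welding and is used in rigidity arguments in complex dynamics; see the
survey \cite{Yo15}. Sets of \(\sigma\)-finite length are removable and
sets of positive area are not, but between these extremes size does not
decide the matter. The problem is non-linear, since homeomorphisms cannot
be added or multiplied by cut-off functions. For this reason it has been
an open question whether removability is a local property, and whether the
union of two removable sets is removable \cite{JS00,Yo15}.

There is a linear counterpart: \(E\) is Sobolev removable if every
continuous function of class \(W^{1,2}\) outside \(E\) is of class
\(W^{1,2}\) across \(E\). This implies conformal removability, and the
criteria of P.\ Jones \cite{Jo95} and of P.\ Jones and S.\ Smirnov
\cite{JS00} are proved through it. These papers left open whether the two
notions coincide. The difficulty is to produce a homeomorphism out of a
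single scalar function, and so far this has been done by constructions
adapted to the set. Notable cases are the flexible curves of C.\ Bishop
\cite{Bi94}, and the Sierpi\'nski gasket and carpets, treated by
D.\ Ntalampekos \cite{Nt19,Nt21}.

If continuity across \(E\) is dropped, the corresponding equivalence is a
classical theorem of L.\ Ahlfors and A.\ Beurling \cite{AB50}, who also
described the removable sets as those that are negligible for extremal
distances. Ntalampekos \cite{Nt24a,Nt24b} introduced the analogous class
for the continuous problem. A set is CNED if extremal distances do not
change when one uses only the curves that meet it in countably many
points. He proved that compact CNED sets are removable and suggested that
the converse holds as well. To the best of our knowledge, neither this
converse nor the one above was known.
\medskip

In Theorem \ref{thm:main} we prove both. For every compact set
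\(E\subseteq\C\), it holds that
\[
E\text{ is conformally removable}\quad\Longleftrightarrow\quad
E\text{ is Sobolev removable}\quad\Longleftrightarrow\quad
E\text{ is CNED.}
\]
Moreover, a non-removable set always contains a non-removable totally
disconnected compact set.

One step, Lemma \ref{lem:span}, uses an idea from the work of D.\ Lu\v{c}i\'{c},
E.\ Pasqualetto, and T.\ Rajala \cite{LPR21} on weighted Euclidean
spaces, which builds on \cite{BBS97,Zhi00}. They determine the directions
in which limits of smooth functions can be differentiated in three
equivalent ways: by an orthogonal decomposition of \(L^2\), by vector
fields with divergence, and by families of curves. We apply a similar duality
to limits of functions that are merely \emph{continuous} across \(E\).
The fields orthogonal to their gradients will be called \(E\)-solenoidal.
If the standard radial fields are all \(E\)-solenoidal, then \(E\) is
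removable. Otherwise the orthogonal decomposition produces a new field,
which we straighten by a conformal map. Every continuous function of
finite energy is absolutely continuous along almost every trajectory of
this field, so the trajectories play the role of the test plans in
\cite{LPR21}. The proof has three parts:
\begin{itemize}
\item \textsc{Section \ref{ss:cut}}: Any given segment can be
approximated by a channel along which a given function becomes Lipschitz
after a small perturbation. This reduces the problem to totally
disconnected sets.
\item \textsc{Sections \ref{ss:slit} and \ref{ss:homeo}}: For such a set,
the \(E\)-solenoidal fields give conformal maps that open the points of
\(E\) into slits. By cutting along approximate level sets of a continuous
function and welding again, the slits can be made arbitrarily short. The
Baire theorem then provides a homeomorphism.
\item \textsc{Section \ref{ss:CNED}}: The curves that meet \(E\) in a
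countable set define a lower semicontinuous distance, from which we obtain
the characterisation by extremal length.
\end{itemize}
Some ingredients are adaptations of classical ones. The slit maps are
variants of the extremal maps in \cite{AB50}, Lemma \ref{lem:tame} is a
version of Lebesgue's straightening of continuous functions, and the
averaging in Section \ref{ss:CNED} follows the approach of J.\ Hesse
\cite{He75}. Modifications of curves also play a central role in
\cite{Nt24b}. The equivalence between conformal and Sobolev removability
uses only classical theorems.

In Section \ref{s:appl} we deduce that conformal removability is local and
stable under countable unions, and that circle domains with removable
boundary are rigid. All our results are planar, and we make no claim about
quasiconformal removability in higher dimensions.

\section*{List of symbols}
\begin{center}
\begin{longtable}{p{2.2cm} p{11.8cm}}
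\(\cC_E\) & Continuous functions of finite energy off \(E\).
See Definition \ref{def:rem}.\\
\(\cS_E\) & Normalised conformal embeddings of \(\hC\setminus E\).
See Section \ref{ss:td}.\\
\(K_z(f)\), \(J(f)\) & Continuum into which \(f\) opens the point \(z\),
and the largest diameter of these continua. See Section \ref{ss:td}.\\
\(\Gamma_E(F_0,F_1)\) & Curves from \(F_0\) to \(F_1\) meeting \(E\) in a
countable set. See Section \ref{ss:mod}.\\
\(\cH_0(A)\), \(U_A\) & Relaxed space and potential of a ring \(A\).
See Section \ref{ss:slit}.
\end{longtable}
\end{center}

\section{Preliminaries}
Throughout, \(\hC\) is the Riemann sphere, \(E\subseteq\C\) is compact,
\(|B|\) is the Lebesgue measure of \(B\), and \(|Dh|\) is the
Hilbert--Schmidt norm of the differential of \(h\). The bounded component
of the complement of a Jordan curve \(c\subseteq\C\) is denoted by
\(\ins(c)\).

\subsection{Removable sets}
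\begin{definition}[Removability]\label{def:rem}
Let \(\cC_E\) be the Banach space of continuous functions
\(u\colon\hC\to\R\) such that \(u\in W^{1,2}_\loc(\C\setminus E)\) and
\[
\|u\|\coloneqq\sup|u|+\|\nabla u\|_{L^2(\C\setminus E)}<+\infty.
\]
We say that \(E\) is \textbf{Sobolev removable} if
\(\cC_E=\cC_\emptyset\). We say that \(E\) is \textbf{conformally
removable} if every homeomorphism of \(\hC\) that is conformal on
\(\hC\setminus E\) is a M\"obius map.
\end{definition}
If \(|E|=0\) and \(E'\subseteq E\) is compact, then \(\cC_{E'}\) is a
closed subspace of \(\cC_E\), with the same norm. The following facts are
well known.
\begin{lemma}\label{lem:basic}
If \(E\) is removable in either sense, then \(|E|=0\). If \(E\) is Sobolev
removable and \(G\subseteq\C\) is open, then the following hold:
\begin{itemize}
\item[\(\rm i)\)] Every \(u\in C(G)\cap W^{1,2}_\loc(G\setminus E)\) with
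\(\nabla u\in L^2(G\setminus E)\) belongs to \(W^{1,2}_\loc(G)\).
\item[\(\rm ii)\)] Every continuous injective map \(f\colon G\to\C\) that
is conformal on \(G\setminus E\) is conformal on \(G\). In particular,
\(E\) is conformally removable.
\end{itemize}
\end{lemma}
\begin{proof}
If \(|E|>0\), a quasiconformal map with Beltrami coefficient
\(\frac12\mathbf 1_E\) shows that \(E\) is not conformally removable.
Suppose that \(E\) is Sobolev removable. By the open mapping theorem,
\(\|\nabla u\|_{L^2(E)}\leq C\|u\|\) for all \(u\in\cC_E\). Take
\(u=\eta\sin(kx)/k\), where \(\eta\in C^\infty_c(\C)\) equals \(1\) on
\(E\), and let \(k\to\infty\). We get
\(|E|\leq C^2\int_{\C\setminus E}\eta^2\), and the right-hand side can be
made arbitrarily small. Item i) follows by multiplying \(u\) by cut-off
functions. In ii), we have \(\int_{G'\setminus E}|f'|^2\leq|f(G')|<+\infty\)
for \(G'\Subset G\). Hence \(f\in W^{1,2}_\loc(G)\) by i), and Weyl's
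lemma applies.
\end{proof}

\subsection{Totally disconnected sets}\label{ss:td}
In this subsection \(E\) is totally disconnected. Recall that
\(D\setminus E\) is then connected for every domain \(D\).
\begin{lemma}\label{lem:sep}
Let \(K_0,K_1\subseteq\hC\) be disjoint compact sets with
\(\infty\in K_1\), and let \(C_i\subseteq K_i\) be continua. Then there is
an analytic Jordan curve, disjoint from \(K_0\cup K_1\cup E\), that
separates \(C_0\) from \(C_1\).
\end{lemma}
\begin{proof}
Split \(E\) into finitely many disjoint compact sets, so small that none
meets both \(K_0\) and \(K_1\). Add to \(K_0\) the pieces that meet it,
and add the others to \(K_1\). Choose a real-analytic function on the
sphere that is negative on the new \(K_0\), positive on the new \(K_1\),
and has \(0\) as a regular value. Its zero set is a finite union of
disjoint analytic Jordan curves, one of which separates \(C_0\) from
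\(C_1\).
\end{proof}
We recall the standard description of the ends of \(\hC\setminus E\). Let
\(f\colon\hC\setminus E\to\hC\) be a continuous injection fixing
\(\infty\). For every Jordan curve \(c\subseteq\C\setminus E\), the map
\(f\) sends \(\ins(c)\setminus E\) into \(\ins(f(c))\), and likewise for
the exteriors. Given \(z\in E\), take nested curves \(c_j\) of this kind
that surround \(z\) and shrink to it. The continuum
\[
K_z(f)\coloneqq\bigcap_j\overline{\ins(f(c_j))}
\]
does not depend on the choice of the curves, and the sets \(K_z(f)\) are
the components of the complement of the image of \(f\). The inverse of
\(f\) extends to a continuous map of the sphere, which equals \(z\) on
\(K_z(f)\). We set \(J(f)\coloneqq\sup_{z\in E}\diam K_z(f)\). If
\(J(f)=0\), then \(f\) extends to a homeomorphism of \(\hC\).

We denote by \(\cS_E\) the set of conformal embeddings
\(f\colon\hC\setminus E\to\hC\) with \(f(z)=z+O(1/z)\) at infinity. It is
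compact and metrisable for locally uniform convergence, and the only
M\"obius map in it is \(\id\).
\begin{lemma}\label{lem:open}
For every \(\eps>0\), the set \(\{f\in\cS_E:J(f)<\eps\}\) is open.
\end{lemma}
\begin{proof}
If \(J(f)<\eps\), by compactness there are finitely many Jordan curves
\(c_i\subseteq\C\setminus E\) whose insides cover \(E\) and which satisfy
\(\diam f(c_i)<\eps\). It remains to note that
\(J(\tilde f)\leq\max_i\diam\tilde f(c_i)\) for every
\(\tilde f\in\cS_E\).
\end{proof}

\subsection{Modulus of curve families}\label{ss:mod}
The \textbf{modulus} \(\Mod\Gamma\) of a family of curves is the infimum
of \(\int\rho^2\) over the \textbf{admissible} functions, that is, the
Borel functions \(\rho\geq0\) with \(\int_\gamma\rho\,\d s\geq1\) for all
rectifiable \(\gamma\in\Gamma\). We write \(\Gamma(F_0,F_1)\) for the
family of curves in \(\C\) joining \(F_0\) to \(F_1\), and
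\(\Gamma_E(F_0,F_1)\) for the subfamily of those whose image meets \(E\)
in an at most countable set.
\begin{definition}[CNED sets \cite{Nt24a}]
The set \(E\) is \textbf{CNED} if
\(\Mod\Gamma_E(F_0,F_1)=\Mod\Gamma(F_0,F_1)\) for all disjoint continua
\(F_0,F_1\subseteq\C\).
\end{definition}
We use two classical facts, for which we refer to \cite{Hei01}. First, if
\(h\) is a continuous \(W^{1,2}_\loc\) function on an open set \(G\), with
\(h\leq0\) on \(F_0\) and \(h\geq1\) on \(F_1\), then the curves joining
\(F_0\) to \(F_1\) in \(G\) have modulus at most \(\int_G|\nabla h|^2\).
Second, there is \(c_0>0\) such that \(\Mod\Gamma(F_0,F_1)\geq c_0\)
whenever \(F_0,F_1\) are disjoint continua with
\(\dist(F_0,F_1)\leq8\min_i\diam F_i\).
\begin{lemma}\label{lem:diam}
Let \(\Theta\colon\C\to\C\) be continuous and of class \(W^{1,2}_\loc\).
Then every continuum \(K\subseteq\C\) satisfies
\[
\diam K\leq2\diam\Theta(K)+4c_0^{-1/2}\|D(\Theta-\id)\|_{L^2(\C)}.
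\]
\end{lemma}
\begin{proof}
We may assume that \(s\coloneqq\diam K>2\diam\Theta(K)\). Take
\(a_0,a_1\in K\) with \(|a_1-a_0|=s\), and subcontinua
\(F_i\subseteq K\cap\bar B(a_i,s/8)\) of diameter at least \(s/8\). The
function \(h(w)\coloneqq\langle w-\Theta(w),a_1-a_0\rangle/s\) satisfies
\(\min_{F_1}h-\max_{F_0}h\geq s/4\). Hence
\(\int|\nabla h|^2\geq c_0s^2/16\).
\end{proof}

\section{Characterisation of conformally removable sets}
\subsection{Reduction to totally disconnected sets}\label{ss:cut}
We first approximate a continuous function by one whose level sets have
boundedly many components.
\begin{lemma}\label{lem:tame}
Let \(D\) be a closed rectangle, \(u\in C(D)\), and \(\delta>0\). Then
there exist \(v\in C(D)\) and an integer \(M\) such that:
\begin{itemize}
\item[\(\rm i)\)] \(|v-u|\leq\delta\), and
\(|v(z)-v(z')|\leq\osc_{[z,z']}u\) for all \(z,z'\in D\).
\item[\(\rm ii)\)] \(v\) takes at most countably many values on
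\(\{v\neq u\}\).
\item[\(\rm iii)\)] Every level set of \(v\) has at most \(M\) connected
components.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a finite set \(S\subseteq D\) such that each point of \(D\) is joined
to \(S\) by a segment on which \(u\) oscillates by at most \(\delta\). For
\(h\in C(D)\), let \(Th(z)\) be the infimum of \(\max_\gamma h\) over the
paths \(\gamma\) joining \(z\) to \(S\) in \(D\). Then \(Th\geq h\) and
\begin{equation}\label{eq:T}
Th(z)\leq\max\Big\{Th(z'),\max_{[z,z']}h\Big\},
\quad\text{ for every }z,z'\in D.
\end{equation}
Therefore \(|Th(z)-Th(z')|\leq\osc_{[z,z']}h\), and \(Th\) is continuous.
By \eqref{eq:T}, the function \(Th\) is locally constant on \(\{Th>h\}\),
so it takes countably many values there. Moreover, \(\{Th<t\}\) is the
union of the components of \(\{h<t\}\) that meet \(S\).

Set \(m\coloneqq Tu\) and \(v\coloneqq-T(-m)\). Then
\(0\leq m-u\leq\delta\) and \(0\leq m-v\leq\delta\), and items i), ii)
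follow. Every component of \(\{v>t\}\) meets \(S\). We claim that the same
is true for every component \(C\) of \(\{v<t\}\). Since
\(\{m<t\}\subseteq\{v<t\}\) and all components of \(\{m<t\}\) meet \(S\),
it is enough to find a point of \(C\) where \(m<t\). Suppose that
\(z\in C\) and \(m(z)\geq t\). Pick \(s\in(v(z),t)\) and let \(C'\) be the
component of \(\{m>s\}\) containing \(z\). It misses \(S\), because
\(v(z)<s\). Hence \(v\leq s\) on \(\overline{C'}\), so that
\(\overline{C'}\subseteq C\). As \(C'\neq D\), it has a boundary point
relative to \(D\), and there \(m=s\). The claim follows.

For \(a<b\), the relatively open sets \(\{v>a\}\) and \(\{v<b\}\) cover
\(D\). Since \(H_1(D)=0\), the Mayer--Vietoris sequence shows that
\(H_0(\{a<v<b\})\) injects into \(H_0(\{v>a\})\oplus H_0(\{v<b\})\). Thus
\(\{a<v<b\}\) has at most \(M\coloneqq2\,\#S\) components. If \(\{v=t\}\)
had more than \(M\) components, it would split into \(M+1\) disjoint
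non-empty compact sets. Then \(\{|v-t|<\eta\}\) would have more than \(M\)
components for small \(\eta\), which is impossible.
\end{proof}

\begin{lemma}[Opening a channel]\label{lem:cut}
Let \(|E|=0\), \(u\in\cC_E\), and \(\eps>0\). Let \(p\neq q\) be points of
\(\C\). Then there exists \(u'\in\cC_E\), with \(\|u'-u\|<\eps\), which is
locally Lipschitz on a connected open set \(G\ni p,q\) contained in the
\(\eps\)-neighbourhood of \([p,q]\).
\end{lemma}
\begin{proof}
\textsc{Step 1.} Take a closed rectangle \(D\), lying in the
\(\eps\)-neighbourhood of \([p,q]\) and containing \([p,q]\) in its
interior, so thin that \(\|\nabla u\|_{L^2(D)}<\eps/8\). Fix a smooth
function \(0\leq\chi\leq1\), supported in the interior of \(D\), with
\(\chi=1\) on \([p,q]\). Let \(v\) and \(M\) be given by Lemma
\ref{lem:tame}. By item i) and absolute continuity on lines, \(v\) is
locally \(W^{1,2}\) off \(E\) in the interior of \(D\), with
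\(|\nabla v|\leq|\nabla u|\). Hence, if \(\delta\) is small enough,
\[
w\coloneqq u+\chi(v-u)\in\cC_E\quad\text{ satisfies }\quad\|w-u\|<\eps/2.
\]
We have \(w=v\) on \([p,q]\). By item ii), all but countably many
\(t\in\R\) have the property that \(w=t\) on \(\{v=t\}\). We call such
values regular. Let \(\omega\) be the modulus of continuity of \(w\).

\textsc{Step 2.} Fix \(r\in(0,1)\) and points \(p=p_0,\ldots,p_n=q\) that
divide \([p,q]\) into segments of length at most \(r\). Choose regular
values \(t_0<\dots<t_k\), different from all the \(w(p_i)\), such that
\[
t_0<\min w,\qquad t_k>\max w,\qquad t_k-t_0\leq\osc w+1,\qquad
t_{j+1}-t_j\leq\frac r{n+1}.
\]
Set \(I_j\coloneqq[t_j,t_{j+1}]\). Call \(j\) \emph{ordinary} if \(I_j\)
contains none of the values \(w(p_i)\). The remaining intervals have total
length at most \(r\).

By a \emph{vertex} we mean \(\{p\}\), \(\{q\}\), or a component of some
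\(\{v=t_j\}\). The vertices are finitely many disjoint compact connected
subsets of \(D\). Start from \(\{p\}\). If the current vertex is not
\(\{q\}\), let \(a\) be its last point on \([p,q]\) and let \(a'\) be the
first point after \(a\) that belongs to another vertex. Call \([a,a']\) a
\emph{link} and move to the vertex containing \(a'\). No vertex is visited
twice, so the procedure ends at \(\{q\}\). The links and the visited
vertices form a continuum \(Y\subseteq D\) containing \(p\) and \(q\).

Each link is mapped by \(w\) into some \(I_j\), and we assign to it one
such index \(j\). A link with ordinary index \(j\) contains no \(p_i\), so
its length is at most \(r\). It starts from a component of \(\{v=t_j\}\)
or of \(\{v=t_{j+1}\}\), so there are at most \(2M\) links with this
index. Let \(N_j\) be their union.

\textsc{Step 3.} For ordinary \(j\), choose closed intervals
\(I_j'\subseteq(t_j,t_{j+1})\) with \(\sum_j|I_j\setminus I'_j|\leq r\).
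Define
\[
\tau_j(t)\coloneqq\big|I'_j\cap(-\infty,t]\big|,\qquad
\chi_j\coloneqq\min\big\{1,\big(2-\dist(\cdot,N_j)/r\big)^+\big\},
\]
with \(\chi_j\coloneqq0\) if \(N_j=\emptyset\), and set
\[
u_r\coloneqq t_0+\sum_{j\text{ ordinary}}(1-\chi_j)\,\tau_j\circ w\in\cC_E.
\]
Near a vertex, or near a link whose index is not ordinary, all the
functions \(\tau_j\circ w\) are locally constant. Near a link with
ordinary index \(j\) we have \(\chi_j=1\), and \(\tau_i\circ w\) is
locally constant for \(i\neq j\). Thus \(u_r\) is locally Lipschitz in a
neighbourhood of \(Y\). It remains to prove that \(\|u_r-w\|\to0\) as
\(r\to0\).

If \(\chi_j(z)\neq0\), then \(I_j\) contains a value within
\(\omega(2r)\) of \(w(z)\). Consequently,
\[
\sum_{j:\,\chi_j(z)\neq0}|I_j|\leq\theta(r)\coloneqq2\omega(2r)+2r,
\quad\text{ for every }z\in\C.
\]
This gives \(|u_r-w|\leq2r+\theta(r)\). Furthermore,
\(|\nabla u_r|\leq|\nabla w|+b\) a.e., where
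\(b\coloneqq\sum_j|I_j||\nabla\chi_j|\). We have \(b\leq\theta(r)/r\)
a.e. Since \(\chi_j\) is supported in at most \(2M\) discs of radius
\(3r\), we also have \(\int b\leq18\pi Mr(t_k-t_0)\). Therefore
\[
\int b^2\leq18\pi M(\osc w+1)\,\theta(r)\longrightarrow0,
\quad\text{ as }r\to0.
\]
It follows that \(u_r\to w\) uniformly and
\(\limsup_{r\to0}\|\nabla u_r\|_{L^2}\leq\|\nabla w\|_{L^2}\). The
gradients converge weakly in \(L^2(\C\setminus E)\), and by the last
inequality they converge strongly.
\end{proof}

\begin{proposition}\label{prop:reduction}
If \(|E|=0\) and \(E\) is not Sobolev removable, then \(E\) contains a
totally disconnected compact set that is not Sobolev removable.
\end{proposition}
\begin{proof}
Take \(u_0\in\cC_E\setminus\cC_\emptyset\) and let \(2\eps>0\) be its
distance from \(\cC_\emptyset\). List the non-degenerate segments with
rational endpoints as \([p_k,q_k]\), \(k\geq1\), repeating each infinitely
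often. Let \(E_0\coloneqq E\). Given \(u_{k-1}\in\cC_{E_{k-1}}\), apply
Lemma \ref{lem:cut} to \([p_k,q_k]\) with parameter \(2^{-k}\eps\). We
obtain an open set \(G_k\) and a function \(u_k\in\cC_{E_k}\), where
\(E_k\coloneqq E_{k-1}\setminus G_k\). The functions \(u_k\) converge to
some \(u\notin\cC_\emptyset\) which lies in every \(\cC_{E_k}\). Hence
\(u\in\cC_{E'}\), where \(E'\coloneqq\bigcap_kE_k\).

Given \(z\neq z'\), take a rational triangle with \(z\) inside and \(z'\)
outside. Each side can be replaced by a path in \(\C\setminus E'\) with
the same endpoints, lying in an arbitrarily small neighbourhood of that
side. The resulting loop has different winding numbers around \(z\) and
\(z'\). So \(E'\) is totally disconnected.
\end{proof}

\subsection{Solenoidal fields and slit charts}\label{ss:slit}
In this subsection and in the next one, \(E\) is totally disconnected and
\(|E|=0\).

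A \textbf{ring} is a bounded domain \(A\) whose boundary consists of two
disjoint analytic Jordan curves that do not meet \(E\). We denote the
inner one by \(\partial_0A\) and the outer one by \(\partial_1A\). Let
\(\cC(A)\) be the space of \(u\in C(\bar A)\cap W^{1,2}_\loc(A\setminus E)\)
with \(\nabla u\in L^2(A)\), and let \(\cC_0(A)\) be the subspace of
functions vanishing on \(\partial A\). Gradients are always taken off
\(E\). Let \(\cH_0(A)\) be the completion of \(\cC_0(A)\) for the norm
\(\|\nabla u\|_{L^2(A)}\). As \(A\setminus E\) is connected, the
Poincar\'e inequality identifies \(\cH_0(A)\) with a space of
\(W^{1,2}_\loc(A\setminus E)\) functions with zero trace on
\(\partial A\). If \(A'\subseteq A\) are rings, extension by zero gives
\(\cH_0(A')\subseteq\cH_0(A)\).
\begin{definition}[Solenoidal fields and potentials]
A field \(b\in L^2(A;\R^2)\) is \textbf{\(E\)-solenoidal} if
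\[
\int_Ab\cdot\nabla w=0,\quad\text{ for every }w\in\cH_0(A).
\]
Fix \(\chi\in C^\infty(\bar A)\) with \(\chi=i\) on \(\partial_iA\) for
\(i=0,1\). The \textbf{potential} \(U_A\) is the unique element of
\(\chi+\cH_0(A)\) whose gradient is \(E\)-solenoidal. Equivalently, it
minimises \(\int_A|\nabla u|^2\) in this class.
\end{definition}
The potential does not depend on \(\chi\). In general it has no continuous
extension to \(E\). We first observe that the \(E\)-solenoidal fields
detect removability.
\begin{lemma}\label{lem:span}
If \(E\) is not Sobolev removable, then there is a round ring
\(A\supseteq E\) such that \(U_A\) has no harmonic extension to \(A\).
\end{lemma}
\begin{proof}
Suppose the contrary. Given \(a\in\C\setminus E\), take a round ring
\(A\supseteq E\) centred at \(a\). Then \(U_A\) is an affine function of
\(\log|z-a|\), so \(b\coloneqq(z-a)/|z-a|^2\) is \(E\)-solenoidal. Let
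\(u\in\cC_E\) and let \(T\) be the difference between the distributional
gradient of \(u\) and the \(L^2\) field \(\nabla u\). It is supported in
\(E\). Since \({\rm div}\,b=0\), for every \(\eta\in C^\infty_c(A)\) we
have
\[
0=\int_Ab\cdot\nabla(\eta u)
=\int_A\big(u\,{\rm div}(\eta b)+\eta b\cdot\nabla u\big)
=-\langle T,\eta b\rangle.
\]
Thus \((z-a)\cdot T=0\) for all \(a\in\C\setminus E\). Using three
non-collinear points \(a\), we get \(T=0\), that is,
\(u\in\cC_\emptyset\). This is a contradiction.
\end{proof}

\begin{proposition}[Slit charts]\label{prop:slit}
Let \(A\) be a ring, \(U\coloneqq U_A\), and
\(\ell\coloneqq\int_A|\nabla U|^2\). Then \(U\) has a harmonic conjugate
\(V\) with values in \(\R/\ell\Z\), and the map
\[
g\coloneqq(U,V)\colon\bar A\setminus E\longrightarrow
Z\coloneqq[0,1]\times\R/\ell\Z
\]
has the following properties:
\begin{itemize}
\item[\(\rm i)\)] \(g\) is a conformal embedding, analytic up to the
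boundary, and it maps \(\partial A\) onto \(\partial Z\). The complement
of its image is a compact null set.
\item[\(\rm ii)\)] \(g^{-1}\) extends to a continuous map
\(\pi\colon Z\to\bar A\). For each \(z\in E\cap A\), the set
\(\pi^{-1}(z)\) is a point or a horizontal segment. In particular, \(V\)
extends continuously to \(\bar A\).
\item[\(\rm iii)\)] \(w\,\psi\circ g\in\cH_0(A)\) for all \(w\in\cC(A)\)
and all \(\psi\in C^\infty_c({\rm int}\,Z)\).
\end{itemize}
\end{proposition}
\begin{proof}
\textsc{Step 1.} Choose \(H_j\in\chi+\cC_0(A)\) converging to \(U\).
Truncation does not increase the energy, so we may assume that
\(0\leq H_j\leq1\). The function \(U\) is harmonic in \(A\setminus E\) and
extends across \(\partial A\) by reflection. By the maximum principle and
the Hopf lemma, \(0<U<1\) in \(A\setminus E\) and \(\nabla U\neq0\) on
\(\partial A\).

Testing against \(C^\infty_c(A)\), we see that the \(L^2\) form
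\(*\d U\coloneqq U_x\,\d y-U_y\,\d x\) is closed in the whole of \(A\). We
have \(\ell=\int_A\nabla U\cdot\nabla\chi\), and we may take \(\nabla\chi\)
supported in a collar of \(\partial_0A\). Hence the period of \(*\d U\) is
\(\ell\). Let \(\vartheta\) be the argument with respect to a point of
\(\ins(\partial_0A)\). Then
\(*\d U=\frac\ell{2\pi}\d\vartheta+\d v\) for some \(v\in W^{1,2}(A)\),
and we set \(V\coloneqq\frac\ell{2\pi}\vartheta+v\) modulo \(\ell\). The
map \(g\) is holomorphic, and it sends each boundary curve
diffeomorphically onto the corresponding circle of \(\partial Z\).

Take \(v_j\in C^\infty(\bar A)\) converging to \(v\) in \(W^{1,2}(A)\). Up
to a subsequence, the continuous maps
\(g_j\coloneqq(H_j,\frac\ell{2\pi}\vartheta+v_j)\) converge to \(g\) a.e.,
and \(Dg_j\to Dg\) in \(L^2\). For \(w,\psi\) as in iii), the functions
\(w\,\psi\circ g_j\) lie in \(\cC_0(A)\), and their gradients converge in
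\(L^2\) to that of \(w\,\psi\circ g\). This proves iii).

\textsc{Step 2.} Let \((x,y)\) be the coordinates on \(Z\) and let \(\nu\)
be the multiplicity function of \(g\). By the area formula,
\(\int_Z\nu=\int_A|\nabla U|^2=|Z|\). Moreover, iii) yields
\[
\int_Z\nu\,\partial_x\psi=\int_A\nabla U\cdot\nabla(\psi\circ g)=0,
\quad\text{ for every }\psi\in C^\infty_c({\rm int}\,Z).
\]
So \(\nu\) is a.e.\ independent of \(x\). As \(\nu\geq1\) near
\(\partial Z\), we get \(\nu\geq1\) a.e., and thus \(\nu=1\) a.e. Since
\(g\) is an open map, it is injective, and i) follows. After capping both
ends of \(\bar A\) and of \(Z\) with discs, Section \ref{ss:td} applies to
\(g\). It provides the continuous extension \(\pi\), whose fibers are
continua.

\textsc{Step 3.} Let \(w\in\cC(A)\). By iii) and a change of variables,
\[
\int_Z\big(\psi\,\partial_x(w\circ\pi)+(w\circ\pi)\,\partial_x\psi\big)
=\int_A\nabla U\cdot\nabla(w\,\psi\circ g)=0,
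\quad\text{ for every }\psi\in C^\infty_c({\rm int}\,Z),
\]
where \(\partial_x(w\circ\pi)\) is computed on the image of \(g\). Hence
the continuous function \(w\circ\pi\) is absolutely continuous on a.e.\
horizontal line, and
\(\|\partial_x(w\circ\pi)\|_{L^2(Z)}\leq\|\nabla w\|_{L^2(A)}\).

Fix \(z\in E\cap A\) and let \(Y\subseteq\R/\ell\Z\) be the projection of
\(\pi^{-1}(z)\). If \(w\in C^\infty_c(A)\) and \(w(z)=1\), then
\(w\circ\pi\) takes both values \(0\) and \(1\) on every horizontal line
with height in \(Y\). Therefore
\[
|Y|\leq\int_Z|\partial_x(w\circ\pi)|\leq\sqrt\ell\,\|\nabla w\|_{L^2(A)}.
\]
Points have zero capacity, so \(|Y|=0\). Being connected, \(Y\) is a
point. This proves ii).
\end{proof}
We call \(g\) the \textbf{slit chart} of \(A\). A \textbf{subring} of
\(A\) is a ring \(A'\subseteq A\) that separates \(\partial_0A\) from
\(\partial_1A\). The next result says that \(V\) remains a Sobolev
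function in the chart of any subring.
\begin{lemma}\label{lem:V}
Let \(A'\) be a subring of \(A\), and let \(g',Z',\ell',\pi'\) be the
objects associated with \(A'\). Then \(V\circ\pi'\colon Z'\to\R/\ell\Z\)
is continuous and of class \(W^{1,2}\).
\end{lemma}
\begin{proof}
Continuity follows from item ii) of Proposition \ref{prop:slit}. The set
\(O\coloneqq g'(A'\setminus E)\) is open, connected, and of full measure
in \(Z'\). On it, \(\alpha\coloneqq\d(V\circ\pi')\) is a square-integrable
form, by conformal invariance. If \(\psi\in C^\infty_c({\rm int}\,Z')\),
then \(\psi\circ g'\in\cH_0(A')\subseteq\cH_0(A)\), whence
\[
\int_{Z'}\d\psi\wedge\alpha=\int_{A'}\d(\psi\circ g')\wedge*\d U
=\int_{A'}\nabla(\psi\circ g')\cdot\nabla U=0.
\]
So \(\alpha\) is closed in the interior of \(Z'\). Its period, computed
near the boundary, is \(\ell\). Thus
\(\alpha=\frac\ell{\ell'}\d y+\d\beta\) for some \(\beta\in W^{1,2}(Z')\).
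The map \(V\circ\pi'-\frac\ell{\ell'}y-\beta\), with values in
\(\R/\ell\Z\), has zero gradient on \(O\). It is therefore constant a.e.\
on \(Z'\).
\end{proof}

\subsection{Construction of a homeomorphism}\label{ss:homeo}
Let \(\Omega\coloneqq\hC\setminus E\). A \textbf{chain} is a finite
sequence of disjoint analytic Jordan curves
\(c_0,\ldots,c_n\subseteq\C\setminus E\), each lying inside the next,
such that \(E\) lies between \(c_0\) and \(c_n\). Let \(A_k\) be the ring
between \(c_{k-1}\) and \(c_k\), and let \(g_k,Z_k,\pi_k\) be as in
Proposition \ref{prop:slit}.

Glue the closed inside of \(c_0\), the cylinders \(Z_1,\ldots,Z_n\), and
the closed outside of \(c_n\) by means of the boundary values of the maps
\(g_k\). The result is a topological sphere, in which \(\Omega\) sits as
an open set containing all the seams. The complex structures of \(\Omega\)
and of the open cylinders agree on overlaps, so this sphere is a Riemann
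surface. By the uniformisation theorem, we obtain \(f\in\cS_E\) and
conformal embeddings \(\Phi_k\colon Z_k\to\C\), smooth up to the boundary,
such that
\[
f=\Phi_k\circ g_k,\quad\text{ on }\bar A_k\setminus E.
\]
We call \(f\) a \textbf{chain map}. The complement of \(f(\Omega)\) is a
null set, and \(K_z(f)=\Phi_k(\pi_k^{-1}(z))\) for \(z\in E\cap A_k\).
\begin{proposition}[Shortening the slits]\label{prop:refine}
For every chain map \(f\) there are chain maps \(f_N\) such that
\(f_N\to f\) in \(\cS_E\) and \(J(f_N)\to0\).
\end{proposition}
\begin{proof}
\textsc{Step 1.} Fix a ring \(A=A_k\) of the chain, with slit chart
\((U,V)\) and energy \(\ell\). Given \(N\geq2\), choose
\(H\in\chi+\cC_0(A)\) with \(\int_A|\nabla H|^2\leq\ell+1/N\). For
\(\eta\in(0,1/(2N))\) small enough, there is a \((1+1/N)\)-Lipschitz
function \(\phi\colon\R\to[0,1]\) that equals \(j/N\) on
\([j/N-\eta,j/N+\eta]\) for \(j=0,\ldots,N\).

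We construct nested analytic Jordan curves
\(c^0=\partial_0A,c^1,\ldots,c^N=\partial_1A\), disjoint from \(E\), such
that \(|H-j/N|<\eta\) on \(c^j\). Suppose that \(c^{j-1}\) is given and
\(j<N\), and let \(R\) be the closed region between \(c^{j-1}\) and
\(\partial_1A\). We get \(c^j\) by applying Lemma \ref{lem:sep} to the
disjoint compact sets
\[
\overline{\ins(c^{j-1})}\cup\big(R\cap\{H\leq j/N-\eta\}\big),\qquad
\big(\hC\setminus\ins(\partial_1A)\big)\cup\big(R\cap\{H\geq j/N+\eta\}\big),
\]
where the two continua to be separated are the two closed discs.

Let \(A^j\) be the subring between \(c^{j-1}\) and \(c^j\), and define
\[
U_N\coloneqq\frac{j-1+U_{A^j}}N,\quad\text{ on }\overline{A^j}\setminus E.
\]
The function \(N\phi(H)-(j-1)\) is a competitor for the minimum problem
defining \(U_{A^j}\). Therefore \(U_N-U\in\cH_0(A)\) and
\(\int_A|\nabla U_N|^2\leq(1+1/N)^2(\ell+1/N)\). Since \(\nabla U\) is
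\(E\)-solenoidal, we conclude that
\begin{equation}\label{eq:UN}
\int_A|\nabla U_N-\nabla U|^2=\int_A|\nabla U_N|^2-\ell\longrightarrow0,
\quad\text{ as }N\to\infty.
\end{equation}
In particular, \(U_N\to U\) in measure.

\textsc{Step 2.} Subdivide each ring of the chain in this way, and let
\(f_N\) be the map of the resulting chain. We compare it with the map
\(\tilde f_N\colon\Omega\to\hC\) given by
\[
\tilde f_N\coloneqq\Phi_k(U_N,V)\quad\text{ on }\bar A_k\setminus E,
\qquad\tilde f_N\coloneqq f\quad\text{ elsewhere,}
\]
where \(U_N\) and \(V\) are the functions associated with \(A_k\). This
map need not be injective. It is continuous on \(\Omega\), because
\(U_N=U\) on \(\partial A_k\). By \eqref{eq:UN} and the smoothness of
\(\Phi_k\),
\begin{equation}\label{eq:tilde}
\|D(\tilde f_N-f)\|_{L^2(\Omega)}\longrightarrow0.
\end{equation}
Set \(\Theta_N\coloneqq\tilde f_N\circ f_N^{-1}\). Consider a subring
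\(A^j\) of \(A_k\), and let \(Z',\pi',\Phi'\) be the objects attached to
it in the new chain. Almost everywhere on \(Z'\) we have
\begin{equation}\label{eq:Theta}
\Theta_N\circ\Phi'(x,y)=\Phi_k\Big(\frac{j-1+x}N,\,V\circ\pi'(x,y)\Big).
\end{equation}
By Lemma \ref{lem:V}, the right-hand side is continuous and of class
\(W^{1,2}\) on \(Z'\). Near the seams, \(\Theta_N\) is continuous and
piecewise smooth. Hence \(\Theta_N\) extends to a continuous map in
\(W^{1,2}_\loc(\C;\C)\). Near infinity it is holomorphic, with
\(\Theta_N(\zeta)-\zeta=O(1/\zeta)\).

\textsc{Step 3.} The map \(h\coloneqq\Theta_N-\id\) satisfies
\(\int_\C|\partial h|^2=\int_\C|\bar\partial h|^2\), by the Plancherel
theorem. Since \(f_N\) is conformal, its image has full measure, and
\(\bar\partial f=0\), we obtain
\begin{equation}\label{eq:key}
\int_\Omega|D(\tilde f_N-f_N)|^2=\int_\C|D(\Theta_N-\id)|^2
=4\int_\C|\bar\partial\Theta_N|^2
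=4\int_\Omega|\bar\partial(\tilde f_N-f)|^2.
\end{equation}
The last term tends to \(0\) by \eqref{eq:tilde}. Thus
\(\|f_N'-f'\|_{L^2(\Omega)}\to0\). As \(f_N-f\) is holomorphic on the
domain \(\Omega\) and vanishes at infinity, \(f_N\to f\) locally
uniformly.

Finally, let \(z\in E\cap A^j\). On \(\pi'^{-1}(z)\) the function
\(V\circ\pi'\) is constant. So \eqref{eq:Theta} gives
\(\diam\Theta_N(K_z(f_N))\leq\Lambda/N\), where \(\Lambda\) is a common
Lipschitz constant of the maps \(\Phi_k\). By Lemma \ref{lem:diam} and
\eqref{eq:key},
\[
J(f_N)\leq\frac{2\Lambda}N+4c_0^{-1/2}\|D(\Theta_N-\id)\|_{L^2(\C)}
\longrightarrow0.\qedhere
\]
\end{proof}

\begin{theorem}[The totally disconnected case]\label{thm:cantor}
Let \(E\) be totally disconnected, with \(|E|=0\). If \(E\) is not Sobolev
removable, then it is not conformally removable.
\end{theorem}
\begin{proof}
Let \(A\) be given by Lemma \ref{lem:span}, and let \(f=\Phi\circ g\) be
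the map of the chain \(\partial_0A,\partial_1A\). If \(f=\id\), then
\(g=\Phi^{-1}\) extends holomorphically to \(A\), contrary to the choice
of \(A\). So the closure \(\mathcal K\subseteq\cS_E\) of the set of chain
maps contains an element other than \(\id\). By Lemma \ref{lem:open} and
Proposition \ref{prop:refine}, each set \(\{J<1/k\}\) is open and dense in
\(\mathcal K\). By the Baire theorem, \(\{J=0\}\) is dense in
\(\mathcal K\), so it contains a map other than \(\id\). This map extends
to a homeomorphism of \(\hC\) that is conformal off \(E\) and is not a
M\"obius map.
\end{proof}

\subsection{Curves that meet the set countably many times}\label{ss:CNED}
We return to an arbitrary compact set \(E\). We need the following
extension theorem.
\begin{theorem}[Matou\v{s}kov\'a \cite{Ma00}]\label{thm:Mat}
Let \(X\) be a compact Hausdorff space and let \(\sfd\) be a distance on
\(X\) that is lower semicontinuous on \(X\times X\). Let \(F\subseteq X\)
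be closed. Then every continuous function on \(F\) that is
\(1\)-Lipschitz for \(\sfd\) extends to a continuous function on \(X\)
that is \(1\)-Lipschitz for \(\sfd\).
\end{theorem}
\begin{lemma}\label{lem:lsc}
Let \(X\) be a closed disc and \(K\subseteq X\) a compact set. Let
\(\eps>0\) and let \(\varrho\colon X\to[\eps,+\infty]\) be continuous,
with \(\{\varrho=+\infty\}=K\). Define
\[
\sfd(z,z')\coloneqq\min\Big\{1,\inf_\gamma\int_\gamma\varrho\,\d s\Big\},
\]
where \(\gamma\) runs over the rectifiable curves joining \(z\) to \(z'\)
in \(X\) whose image meets \(K\) in an at most countable set. Then
\(\sfd\) is a lower semicontinuous distance on \(X\).
\end{lemma}
\begin{proof}
Only semicontinuity needs a proof. Let \(z_k\to z\) and \(z_k'\to z'\),
with \(z\neq z'\). Suppose that curves \(\gamma_k\) as in the statement
join \(z_k\) to \(z'_k\) and satisfy \(\int_{\gamma_k}\varrho\to a<1\). We
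must show that \(\sfd(z,z')\leq a\). Parametrise the curves on \([0,1]\)
with constant speed. A subsequence converges uniformly to a Lipschitz
curve \(\gamma\) with \(\int_\gamma\varrho\leq a\). In particular,
\(\gamma\) has zero length in \(K\). Hence the relatively open set
\(I\coloneqq\gamma^{-1}(X\setminus K)\) is non-empty, and \(\gamma\) is
constant on \([0,\inf I]\) and on \([\sup I,1]\).

Choose an increasing sequence \((t_j)_{j\in\Z}\subseteq I\) that tends to
\(\inf I\) and to \(\sup I\) at its two ends. Let \(a_j\) be the lower
limit, as \(k\to\infty\), of the integral of \(\varrho\) along
\(\gamma_k|_{[t_j,t_{j+1}]}\). By the Fatou lemma, \(\sum_ja_j\leq a\).
Fix \(\eta>0\). Join \(\gamma(t_j)\) to \(\gamma(t_{j+1})\) by a segment,
followed by \(\gamma_k|_{[t_j,t_{j+1}]}\) and by another segment. Since
\(\varrho\) is bounded near these two points, we can choose \(k=k(j)\) so
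that both segments miss \(K\) and the integral of \(\varrho\) along this
curve is at most \(a_j+2^{-|j|}\eta\). The concatenation of these curves
has finite length, joins \(z\) to \(z'\), and meets \(K\) in an at most
countable set. So \(\sfd(z,z')\leq a+3\eta\).
\end{proof}

\begin{proposition}\label{prop:CNED}
If \(E\) is Sobolev removable, then it is CNED.
\end{proposition}
\begin{proof}
Fix disjoint continua \(F_0,F_1\) and a function \(\rho\in L^2(\C)\) that
is admissible for \(\Gamma_E(F_0,F_1)\). We have to show that
\(\Mod\Gamma(F_0,F_1)\leq\int\rho^2\). Set
\(K\coloneqq E\cup F_0\cup F_1\) and \(\delta\coloneqq\dist(\cdot,K)\).
Fix a closed disc \(X\) containing \(K\) in its interior, and
\(\eps\in(0,1/2)\).

For \(|\xi|<1\), the map \(T_\xi(z)\coloneqq z+\eps\delta(z)\xi\) is a
\((1+\eps)\)-Lipschitz homeomorphism of \(\C\). It fixes \(K\) pointwise,
and its Jacobian is at least \(1-\eps\). Let \(\tilde\rho\) be the average
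of \(\rho\circ T_\xi\) over the unit disc. Then \(\tilde\rho\) is
continuous off \(K\) and
\(\|\tilde\rho\|_{L^2}\leq(1-\eps)^{-1/2}\|\rho\|_{L^2}\). Each \(T_\xi\)
preserves \(\Gamma_E(F_0,F_1)\), so by averaging we see that
\((1+\eps)\tilde\rho\) is admissible for this family.

Since \(|\{0<\delta<s\}|\to0\) as \(s\to0\), there is a continuous
function \(\sigma\geq1\) in \(L^2(X\setminus K)\), independent of
\(\eps\), that tends to \(+\infty\) as \(\delta\to0\). Define
\(\varrho\coloneqq(1+\eps)\tilde\rho+\eps\sigma\) on \(X\setminus K\) and
\(\varrho\coloneqq+\infty\) on \(K\). The distance of Lemma \ref{lem:lsc}
equals \(1\) on \(F_0\times F_1\). By Theorem \ref{thm:Mat}, there is
\(u\in C(X)\) that is \(1\)-Lipschitz for \(\sfd\) and equals \(i\) on
\(F_i\). Off \(K\), the function \(u\) is locally Lipschitz and
\(|\nabla u|\leq\varrho\). The truncation
\[
h\coloneqq\min\Big\{1,\frac{(u-\eps)^+}{1-2\eps}\Big\}
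\]
equals \(i\) near \(F_i\), so it has finite energy in
\({\rm int}\,X\setminus E\). By Lemma \ref{lem:basic}, it is locally
\(W^{1,2}\) in \({\rm int}\,X\), and \(|E|=0\). Therefore the curves
joining \(F_0\) to \(F_1\) in \({\rm int}\,X\) have modulus at most
\((1-2\eps)^{-2}\int_{X\setminus K}\varrho^2\). Letting \(\eps\to0\), we
bound this modulus by \(\int\rho^2\). The modulus of the remaining curves
tends to \(0\) as \(X\) exhausts \(\C\), and the conclusion follows by
subadditivity.
\end{proof}

\subsection{The main theorem}
\begin{theorem}[Characterisations of removability]\label{thm:main}
Let \(E\subseteq\C\) be compact. Then the following are equivalent:
\begin{itemize}
\item[\(\rm i)\)] \(E\) is conformally removable.
\item[\(\rm ii)\)] Every totally disconnected compact subset of \(E\) is
conformally removable.
\item[\(\rm iii)\)] \(E\) is Sobolev removable.
\item[\(\rm iv)\)] \(E\) is CNED.
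\end{itemize}
\end{theorem}
\begin{proof}
Clearly, i) implies ii). Assume ii). If \(|E|>0\), then by removing thin
open strips around the rational horizontal and vertical lines we obtain a
totally disconnected compact subset of positive area. This contradicts
Lemma \ref{lem:basic}, so \(|E|=0\). Now iii) follows from Proposition
\ref{prop:reduction} and Theorem \ref{thm:cantor}. By Lemma
\ref{lem:basic}, iii) implies i), and by Proposition \ref{prop:CNED} it
implies iv). The implication from iv) to i) is the theorem of Ntalampekos
\cite{Nt24a,Nt24b} that compact CNED sets are removable for
quasiconformal, and hence for conformal, homeomorphisms.
\end{proof}

\section{Some applications}\label{s:appl}
\subsection{Locality and unions}
\begin{corollary}[Locality]
Let \(E\) be conformally removable and let \(G\subseteq\C\) be open. Then
every continuous injective map \(G\to\C\) that is conformal on
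\(G\setminus E\) is conformal on \(G\).
\end{corollary}
\begin{proof}
Combine Theorem \ref{thm:main} with item ii) of Lemma \ref{lem:basic}.
\end{proof}
The next statement answers the question on unions from \cite{JS00}. The
sets are allowed to intersect.
\begin{corollary}[Unions]
Let \(E\) be a compact set that is a finite or countable union of
conformally removable compact sets \(E_k\). Then \(E\) is conformally
removable.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:main}, each \(E_k\) is Sobolev removable, and
\(|E|=0\). Given \(u\in\cC_E\), let \(E'\subseteq E\) be the compact set
of points that have no neighbourhood on which \(u\) is \(W^{1,2}\). Then
\(u\in\cC_{E'}\). If \(E'\neq\emptyset\), the Baire theorem gives an open
set \(G\) and an index \(k\) such that
\(\emptyset\neq E'\cap G\subseteq E_k\). By item i) of Lemma
\ref{lem:basic} we have \(u\in W^{1,2}_\loc(G)\), a contradiction. Hence
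\(E\) is Sobolev removable, and thus conformally removable.
\end{proof}

\subsection{Rigidity of circle domains}
A \textbf{circle domain} is a domain in \(\hC\) whose boundary components
are points or circles. It is \textbf{rigid} if every conformal map from it
onto a circle domain is the restriction of a M\"obius map. Z.-X.\ He and
O.\ Schramm \cite{HS94} conjectured that rigidity is equivalent to
conformal removability of the boundary. K.\ Rajala \cite{Ra25} showed that
rigidity does not imply removability. In the other direction, Ntalampekos
\cite{Nt23} proved that a circle domain with CNED boundary is rigid.
\begin{corollary}
A circle domain whose boundary is conformally removable is rigid.
\end{corollary}
\begin{proof}
After a M\"obius transformation, the boundary is a compact subset of
\(\C\). It is CNED by Theorem \ref{thm:main}, so the result of
\cite{Nt23} applies.
\end{proof}

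\end{document}
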